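\documentclass[11pt]{article}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{array}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prb}{\mathbb{P}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Bin}{\operatorname{Bin}}
\newcommand{\dd}{\,\mathrm{d}}

\title{An Optimal $O(\log n/\sqrt{\log\log n})$-Padded Decomposition\\ for Euclidean Point Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
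\maketitle

\begin{abstract}
We prove that the worst-case padding parameter of $n$ points in Euclidean space of unrestricted dimension is $\Theta(\log n/\sqrt{\log\log n})$. The previous upper bound was $O(\log n)$, which holds in every metric space (Bartal, FOCS '96), and the previous lower bound was $\Omega(\log n/\log\log n)$.

We also determine the tradeoff between radius and probability. For $2\le t\le\sqrt n$, the best probability with which clusters of diameter $\Delta$ can keep each ball of radius $\Delta/t$ intact is $n^{-\Theta(1/(t\sqrt{\log t}))}$. The upper bound is a randomized polynomial-time algorithm that perturbs a point by Gaussian noise, denoises it against the point set, and perturbs it again. The lower bound is attained on a skeleton of the cube. Both extend to $L_p$ for every $2<p<\infty$, and they give the optimal exponent for sparse covers, up to a constant factor.
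\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}\label{sec:intro}

A \emph{padded decomposition} cuts a metric space at random into clusters of small diameter, in such a way that each point is likely to be far from all other clusters. It is a basic tool in both algorithm design and metric geometry. Its uses include distributed computing~\cite{AP90,LS93}, flow--cut theorems~\cite{KPR93}, metric embeddings~\cite{Bar96,Rao99,KLMN05} and Lipschitz extension~\cite{LN05}.

Let $X$ be a finite metric space, and let $B(x,r)=\{y\in X:\dist(x,y)\le r\}$. A partition of $X$ is \emph{$\Delta$-bounded} if all its clusters have diameter at most $\Delta$. A point $x$ is \emph{$r$-padded} if $B(x,r)$ lies in one cluster. The \emph{padding parameter} $\beta(X)$ is the infimum of those $\beta\ge1$ for which every $\Delta>0$ admits a random $\Delta$-bounded partition with
\begin{equation*}
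  \Prb[x\text{ is }\gamma\Delta\text{-padded}]\ge e^{-\beta\gamma}
  \qquad\text{for all }x\in X\text{ and }0\le\gamma\le1/\beta.
\end{equation*}
Some authors only ask for probability $\frac12$ at radius $\Delta/\beta$. The two versions agree up to a constant factor (Lemma~\ref{lem:all-radii}).

\subsection{Padded Decompositions}

The worst-case padding parameter is known for the main families of metrics in which it has been studied. It is $\Theta(\log n)$ for $n$-point metrics~\cite{LS93,Bar96}, and $\Theta(\log\lambda)$ for metrics with doubling constant $\lambda$~\cite{GKL03}. For $K_r$-minor-free graphs, a line of work that began with~\cite{KPR93} recently ended in the tight bound $\Theta(\log r)$ of Conroy and Filtser~\cite{CF25}.

One basic family is missing from this list: \emph{what is the padding parameter of $n$ points in Euclidean space, and is it any smaller than that of an arbitrary metric?}

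\subsection{Decompositions of Euclidean Point Sets}

Table~\ref{tab:history} shows what earlier results give for this family. To our knowledge, no better bound has appeared on either side.

\begin{table}[ht]
\centering\small
\caption{Bounds on the worst-case padding parameter of $n$ Euclidean points.}
\label{tab:history}
\begin{tabular}{|c|c|c|p{6.9cm}|}
\hline
Year & Paper & Bound & Method \\
\hline
1993--96 & \cite{LS93,Bar96} & $O(\log n)$ & \textbf{Metric.} Balls with random radii. \\
2003 & \cite{LN03} & $\Omega(\log n/\log\log n)$ & \textbf{Volume.} The bound $\Omega(d)$ for $\R^d$, applied to a net of $d^{O(d)}$ points. \\
2026 & \textbf{Ours} & $O(\log n/\sqrt{\log\log n})$ & \textbf{Gaussian.} Denoising at a random scale. \\
2026 & \textbf{Ours} & $\Omega(\log n/\sqrt{\log\log n})$ & \textbf{Volume.} A skeleton of the cube. \\
\hline
\end{tabular}
\end{table}

\paragraph{Upper bounds from general metrics.}
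The best known decomposition of a high-dimensional point set makes no use of its geometry. Its guarantee is as follows.

\begin{theorem}[{\cite[Lemma~3.1]{MN07}}, special case]\label{thm:general}
For every metric space $X$ with at most $n$ points and every $\Delta>0$, there is a random $\Delta$-bounded partition such that $\Prb[x\text{ is }r\text{-padded}]\ge n^{-16r/\Delta}$ for all $x\in X$ and $0<r\le\Delta/8$.
\end{theorem}

Reducing the dimension to $O(\log n)$~\cite{JL84} does not help, because the padding parameter of $\R^d$ is $\Theta(d)$ (\cite{LN03}; see also~\cite[Theorem~69]{Nao24}).

\paragraph{Pairs and balls.}
Geometry is known to help if one only wants to keep a fixed \emph{pair} of points together. Charikar, Chekuri, Goel, Guha and Plotkin~\cite{CCG+98} showed that a pair at distance $r$ can be separated with probability $O(\sqrt{\log n}\cdot r/\Delta)$, which is optimal. Naor and Ren~\cite{NR26} proved the same bound in $L_p$ for $2<p<\infty$; see also~\cite{KP25,KPS25}. A ball, however, may contain polynomially many points, and these results give no improvement for padding.

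\subsection{Our Results}

We show that Euclidean geometry gains a factor of $\sqrt{\log t}$ in the exponent of Theorem~\ref{thm:general}, where $t=\Delta/r$, and that it gains no more.

\begin{theorem}\label{thm:upper}
There is an absolute constant $C$ with the following property. Let $2\le t\le n$ and $\Delta>0$, and let $X$ be a set of at most $n$ points in Euclidean space. Then $X$ has a random $\Delta$-bounded partition, samplable in polynomial time, such that for every $x\in X$,
\begin{equation*}
  \Prb[x\text{ is }(\Delta/t)\text{-padded}]\ge\exp\left(-\frac{C\log n}{t\sqrt{\log t}}\right).
\end{equation*}
\end{theorem}

\begin{theorem}\label{thm:lp}
For every $2<p<\infty$, a random partition with the guarantee of Theorem~\ref{thm:upper} exists for subsets of $L_p$, with $C$ replaced by a constant $C_p$.
\end{theorem}

\begin{theorem}\label{thm:lower}
There are absolute constants $c>0$ and $n_0$ with the following property. Let $1\le p\le2$, $n\ge n_0$ and $2\le t\le\sqrt n$. Then there are a set $X\subset\ell_p$ of at most $n$ points and a number $\Delta>0$ such that, for every random $\Delta$-bounded partition of $X$, some $x\in X$ satisfies
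\begin{equation*}
  \Prb[x\text{ is }(\Delta/t)\text{-padded}]\le\exp\left(-\frac{c\log n}{t(\log t)^{1-1/p}}\right).
\end{equation*}
\end{theorem}

For $p=2$ the two exponents match, which answers the question above.

\begin{theorem}\label{thm:main}
Fix $2\le p<\infty$. The supremum of $\beta(X)$ over all $X\subset L_p$ with $|X|\le n$ is $\Theta(\log n/\sqrt{\log\log n})$.
\end{theorem}

\begin{proof}
Let $t=K\log n/\sqrt{\log\log n}$ for a constant $K>0$, so that $\log t=(1+o(1))\log\log n$. If $K$ is large, then Theorem~\ref{thm:upper} or~\ref{thm:lp} gives padding probability at least $\frac12$ at radius $\Delta/t$. Lemma~\ref{lem:all-radii} then gives $\beta(X)\le8t$.

If $K$ is small, then the bound in Theorem~\ref{thm:lower} for $\ell_2$ is less than $1/e$, so its point set has $\beta(X)\ge t$. This set embeds isometrically into every $L_p$.
\end{proof}

\subsection{New Bounds on Sparse Covers}

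A \emph{$(t,s,\Delta)$-cover} of $X$ is a family of clusters of diameter at most $\Delta$ such that every ball $B(x,\Delta/t)$ lies in some cluster and every point lies in at most $s$ clusters. Awerbuch and Peleg~\cite{AP90} showed that $s=O(t)\cdot n^{O(1/t)}$ suffices in every metric space. Our theorems give the right exponent in the Euclidean case.

\begin{corollary}\label{cor:cover}
Fix $2\le p<\infty$, and let $n\ge n_0$ and $2\le t\le\sqrt n/2$. Every set of at most $n$ points in $L_p$ has, for every $\Delta$, a $(t,s,\Delta)$-cover with $s=O(\log n)\cdot n^{O(1/(t\sqrt{\log t}))}$. For some such set and some $\Delta$, every $(t,s,\Delta)$-cover has $s\ge n^{\Omega(1/(t\sqrt{\log t}))}$.
\end{corollary}

\begin{proof}
Let $\delta$ be the probability guaranteed by Theorem~\ref{thm:upper} or~\ref{thm:lp}, and draw $\lceil2\delta^{-1}\log n\rceil$ independent partitions. With probability at least $1-1/n$, every point is padded in one of them. Their clusters then form the required cover.

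Conversely, take a $(t,s,\Delta)$-cover and put $r=\Delta/(2t)$. Call $\{y:B(y,r)\subseteq K\}$ the interior of a cluster $K$. Order the clusters uniformly at random, and assign each point to the first interior containing it. The ball $B(x,r)$ lies in the interior of a cluster that contains $B(x,2r)$. It meets at most $s$ interiors, since each of their clusters contains $x$. Thus every $x$ is $r$-padded with probability at least $1/s$, and we apply Theorem~\ref{thm:lower} in $\ell_2$ with $2t$ in place of $t$.
\end{proof}

\subsection{Organization}

Section~\ref{sec:overview} explains the ideas, and Section~\ref{sec:prelim} collects standard tools. Section~\ref{sec:upper} constructs the partition of Theorem~\ref{thm:upper}, and Section~\ref{sec:lower} proves Theorem~\ref{thm:lower}. Appendix~\ref{sec:lp} treats $L_p$, and Appendix~\ref{sec:impl} treats the running time.

\section{Overview of Proof}\label{sec:overview}

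\subsection{The Upper Bound (Section~\ref{sec:upper})}

\paragraph{Overlapping distributions.}
Suppose that each point $x$ has a distribution $P(x,\cdot)$ on nearby centers. Define the \emph{overlap} of a ball $B$ as $\sum_c\min_{y\in B}P(y,c)$. Correlated sampling turns such distributions into a partition whose padding probability is essentially the overlap (Lemma~\ref{lem:rounding}).

The natural choice is to scale $\Delta$ to order $\sqrt{\log n}$, add a standard Gaussian vector $g$ to $x$, and take the nearest point of $X$. The log-densities of $x+g$ and $y+g$ differ by about $\ip{g}{y-x}$. The maximum of this quantity over a ball of radius $\Delta/t$ can be of order $(\log n)/t$, so we only recover Theorem~\ref{thm:general}.

\paragraph{Our algorithm.}
Before adding this noise, we add a smaller noise of variance $1/s$ and then try to remove it. That is, we replace the noisy point by the posterior mean of the original point under the uniform prior on $X$. Let $e_x(s)$ be the mean squared error of this step. The number $s\,e_x(s)$ plays the role of the dimension of $X$ near $x$ at noise level $1/s$.

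\paragraph{Proof approach.}
We prove two facts about this number. First, it replaces $\log n$ in the maximum above: up to a lower-order term, the loss is of order $(\Delta/t)\sqrt{s\,e_x(s)}$, however many points the ball contains. The reason is that the output reveals little about the first noise (Lemma~\ref{lem:leak}).

Second, a set of $n$ points cannot have large dimension at all scales, since $\int e_x(s)\dd s\le2\log n$ (Lemma~\ref{lem:budget}). We are free to choose $s$ anywhere in $[1,\sqrt t]$. A random choice on the logarithmic scale makes $s\,e_x(s)=O(\log n/\log t)$ on average, for every $x$. The square root of this saving is the factor $\sqrt{\log t}$.

\subsection{The Lower Bound (Section~\ref{sec:lower})}

A grid of resolution $1/t$ in $[0,1]^d$ has about $t^d$ points, so it allows only $d\approx\log n/\log t$. We keep only the grid points with at most $k\approx d/\log t$ fractional coordinates. There are $e^{O(d)}$ of them, so $d$ can be of order $\log n$.

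We map most of the solid cube onto this set by applying a staircase function to each coordinate. A short $\ell_\infty$ move in the solid cube changes at most $2k$ coordinates of the image, so it is short in the Euclidean norm as well. The Brunn--Minkowski inequality in the solid cube then bounds the measure of the padded points.

\section{Preliminaries}\label{sec:prelim}

Logarithms are natural, and $\norm{\cdot}$ without a subscript is the Euclidean norm. A finite Euclidean set is regarded as a subset of $\R^D$ for some finite $D$.

\subsection{Gaussian Notation and Bounds}

We write $g,g'$ for independent standard Gaussian vectors in $\R^D$, and $\phi$ for their density.

\begin{fact}\label{fact:gauss}
Let $v\in\R^D$.
\begin{enumerate}
\item[(i)] For $a\ge0$, we have $\Prb[\ip{g}{v}>a\norm v]\le e^{-a^2/2}$.
\item[(ii)] For measurable $f\ge0$,
\begin{equation*}
 \E[f(g+v)]=\E\bigl[f(g)e^{\ip{g}{v}-\norm v^2/2}\bigr],
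 \qquad
 \E[f(g)]=\E\bigl[f(g+v)e^{-\ip{g}{v}-\norm v^2/2}\bigr].
\end{equation*}
\item[(iii)] If $b:\R^D\to\R^D$ is smooth and bounded with bounded derivative, then $\E\ip{g}{b(g)}=\E[\operatorname{div}b(g)]$.
\end{enumerate}
\end{fact}

\subsection{From One Radius to All Radii}

The following reduction is standard (compare~\cite{LN03}). We include its proof for completeness.

\begin{lemma}\label{lem:all-radii}
Let $t\ge1$. Suppose that, for every $\Delta$, some random $\Delta$-bounded partition of $X$ makes each point $(\Delta/t)$-padded with probability at least $\frac12$. Then $\beta(X)\le8t$.
\end{lemma}

\begin{proof}
Put $r=\Delta/t$, and repeat the following round independently. Draw a partition, let $Y$ be its set of $r$-padded points, and draw $R$ uniformly from $[0,r]$. For each cluster $K$, form the set $\{z:\dist(z,Y\cap K)\le R\}$, which is a subset of $K$. Each point joins the first set that ever contains it. Almost surely this defines a $\Delta$-bounded partition.

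Let $B=B(x,\gamma\Delta)$ with $\gamma\le1/(8t)$. In one round, $B$ is contained in a single set if $x\in Y$ and $R\ge\gamma\Delta$. This has probability at least $\frac14$. It meets a set without being contained in one only if $|R-\dist(x,Y)|\le\gamma\Delta$. This has probability at most $2\gamma t$. Hence the first round that meets $B$ keeps it intact with probability at least $1/(1+8\gamma t)\ge e^{-8t\gamma}$.
\end{proof}

\section{Finding a Padded Partition by Gaussian Denoising}\label{sec:upper}

In this section, $X\subset\R^D$ has at most $n$ points, and we assume $4\le t\le n$ until Section~\ref{sec:finish}. We rescale $X$ so that $\Delta$ takes the value in Table~\ref{tab:params}.

\begin{table}[ht]
\centering\small
\caption{Notation for Section~\ref{sec:upper}.}
\label{tab:params}
\begin{tabular}{lll}
\hline
Symbol & Value & Role\\
\hline
$a$ & $\sqrt{8\log n}$ & Gaussian threshold, with $e^{-a^2/2}=n^{-4}$\\
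$\Delta$ & $48a$ & diameter bound\\
$\rho$ & $2\Delta/t$ & twice the padding radius\\
$s$ & random in $[1,\sqrt t]$ & inverse variance of the first noise\\
\hline
\end{tabular}
\end{table}

\subsection{Algorithmic Framework}

For $s>0$, define the \emph{denoiser}
\begin{equation*}
  m_s(z)=\frac{\sum_{y\in X}y\,e^{-s\norm{z-y}^2/2}}{\sum_{y\in X}e^{-s\norm{z-y}^2/2}}.
\end{equation*}
Algorithm~\ref{alg:center} uses it to choose a random center for a point. Let $P(x,c)$ be the probability that it returns $c$ on input $x$.

\begin{algorithm}[H]
\caption{\textsc{RandomCenter}}\label{alg:center}
\begin{algorithmic}[1]
\Require a point $x\in X$
\State Draw $s\in[1,\sqrt t]$ with density $2/(s\log t)$, and independently draw $g,g'$
\State $U\gets m_s(x+g/\sqrt s)+g'$
\State \Return the point of $X$ nearest to $U$, with ties broken by a fixed order
\end{algorithmic}
\end{algorithm}

Algorithm~\ref{alg:round} turns any stochastic matrix into a partition. It is a variant of correlated rounding~\cite{KT02} with exponential clocks~\cite{BNS13}. A quotient with denominator $0$ is read as $+\infty$.

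\begin{algorithm}[H]
\caption{\textsc{ClockPartition}}\label{alg:round}
\begin{algorithmic}[1]
\Require a stochastic matrix $Q$ indexed by $X\times X$
\State $\pi^Q_x(c)\gets\mathbf 1[\norm{x-c}\le\Delta/4]\cdot\min_{y\in B(x,\rho)}Q(y,c)$ for all $x,c\in X$
\State Draw independent exponential variables $(E_c)_{c\in X}$ of mean $1$
\For{$x,c\in X$}
\State $x$ \emph{claims} $c$ if $\pi^Q_x(c)>0$ and $E_c/\pi^Q_x(c)<E_{c'}/Q(x,c')$ for all $c'\ne c$
\EndFor
\State $K_c\gets\bigcup\{B(x,\rho/2):x\text{ claims }c\}$ for all $c\in X$
\State \Return the nonempty sets $K_c$, together with all other points as singletons
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:rounding}
Algorithm~\ref{alg:round} returns a $\Delta$-bounded partition in which each $x\in X$ is $(\Delta/t)$-padded with probability at least $\sum_c\pi^Q_x(c)$.
\end{lemma}

\begin{proof}
Write $\pi=\pi^Q$. Suppose that $x$ claims $c$ and $y$ claims $c'\ne c$, where $\norm{x-y}\le\rho$ and possibly $x=y$. Then $\pi_x(c)\le Q(y,c)$ and $\pi_y(c')\le Q(x,c')$, so
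\begin{equation*}
 \frac{E_c}{Q(y,c)}\le\frac{E_c}{\pi_x(c)}<\frac{E_{c'}}{Q(x,c')}\le\frac{E_{c'}}{\pi_y(c')}<\frac{E_c}{Q(y,c)},
\end{equation*}
which is impossible. Hence each point claims at most one center, and the sets $K_c$ are disjoint. Every point of $K_c$ is within $\Delta/4+\Delta/t\le\Delta/2$ of $c$, so the partition is $\Delta$-bounded.

A point that claims a center is $(\Delta/t)$-padded. When $\pi_x(c)>0$, the event that $x$ claims $c$ says that a clock of rate $\pi_x(c)$ rings before independent clocks of total rate $1-Q(x,c)$. Its probability is
\begin{equation*}
 \frac{\pi_x(c)}{\pi_x(c)+1-Q(x,c)}\ge\pi_x(c),
\end{equation*}
because $\pi_x(c)\le Q(x,c)$. These events are disjoint for different $c$.
\end{proof}

It remains to show that $P(x,\cdot)$ is concentrated near $x$, and that the rows of $P$ overlap on each ball. For the rest of the section, fix $x\in X$ and write $v_y=y-x$ for $y\in X$. Expanding the squares in the definition of $m_s$ gives
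\begin{equation}\label{eq:b}
  b:=m_s(x+g/\sqrt s)-x=\sum_{y\in X}w_yv_y,
  \qquad
  w_y=\frac{\exp(\sqrt s\ip{g}{v_y}-s\norm{v_y}^2/2)}{Z},
\end{equation}
where $Z$ is the sum of the numerators. The term $y=x$ shows that $Z\ge1$. On input $x$, Algorithm~\ref{alg:center} has $U=x+b+g'$.

\subsection{The Distance to the Center}

\begin{lemma}\label{lem:near}
We have $\sum_{c:\norm{c-x}>\Delta/4}P(x,c)\le2n^{-3}$.
\end{lemma}

\begin{proof}
By Fact~\ref{fact:gauss}(i), with probability at least $1-2n^{-3}$ we have $\ip{g}{v_y}\le a\norm{v_y}$ and $\ip{g'}{v_y}\le a\norm{v_y}$ for all $y\in X$. Assume that this holds.

If $\norm{v_y}\ge4a$, then $\sqrt s\ip{g}{v_y}\le s\norm{v_y}^2/4$, since $s\ge1$. Together with $Z\ge1$, this gives $w_y\le e^{-\norm{v_y}^2/4}$. The function $\tau e^{-\tau^2/4}$ decreases for $\tau\ge\sqrt2$, so $w_y\norm{v_y}\le4ae^{-4a^2}=4an^{-32}$. The remaining points contribute at most $4a$ to $\sum_yw_y\norm{v_y}$. Thus $\norm b\le4a+4an^{-31}\le5a$.

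The returned point $c$ satisfies $\norm{U-c}\le\norm{U-x}$. Therefore
\begin{equation*}
 \norm{v_c}^2\le2\ip{b+g'}{v_c}\le12a\norm{v_c},
\end{equation*}
and so $\norm{v_c}\le12a=\Delta/4$.
\end{proof}

\subsection{The Overlap on a Ball}

\begin{lemma}[Overlap]\label{lem:overlap}
We have
\begin{equation*}
 \sum_{c\in X}\min_{y\in B(x,\rho)}P(y,c)\ge\exp\left(-2\rho\sqrt{\frac{\log n}{\log t}}-\frac{\sqrt t\,\rho^2}{2}\right).
\end{equation*}
\end{lemma}

For a fixed $s>0$, define
\begin{equation*}
 e_x(s)=\E\norm b^2,
 \qquad
 h_s(u)=\frac{\E[g\,\phi(u-x-b)]}{\E[\phi(u-x-b)]}.
\end{equation*}
Thus $h_s(U)=\E[g\mid U]$ when $s$ is fixed. In particular, $h_s(U)$ is square integrable. We derive Lemma~\ref{lem:overlap} from the next two lemmas and prove them afterwards.

\begin{lemma}\label{lem:leak}
For every fixed $s>0$, we have $\E\norm{h_s(U)}^2\le e_x(s)$.
\end{lemma}

\begin{lemma}\label{lem:budget}
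We have $\int_0^\infty e_x(s)\dd s\le2\log n$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:overlap}]
Given $s$, the vector computed in line~2 of Algorithm~\ref{alg:center} on input $y$ has density
\begin{equation*}
 q_s(y,u)=\E\bigl[\phi\bigl(u-m_s(y+g/\sqrt s)\bigr)\bigr].
\end{equation*}
Changing the input from $x$ to $y$ has the same effect as replacing $g$ by $g+\sqrt s\,v_y$. Hence Fact~\ref{fact:gauss}(ii) and Jensen's inequality give
\begin{align*}
 q_s(y,u)
 &=\E\bigl[\phi(u-x-b)\exp\bigl(\sqrt s\ip{g}{v_y}-s\norm{v_y}^2/2\bigr)\bigr]\\
 &\ge q_s(x,u)\exp\bigl(\sqrt s\ip{h_s(u)}{v_y}-s\norm{v_y}^2/2\bigr).
\end{align*}
Put $\eta_s(u)=\rho\sqrt s\,\norm{h_s(u)}+s\rho^2/2$. Then
\begin{equation}\label{eq:dominate}
 q_s(y,u)\ge q_s(x,u)e^{-\eta_s(u)}\qquad\text{for all }y\in B(x,\rho).
\end{equation}
The right-hand side does not depend on $y$, so no union bound over the ball is needed.

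Let $V_c$ be the set of vectors $u$ for which line~3 returns $c$. These sets partition $\R^D$. Integrating~\eqref{eq:dominate} over $V_c$, averaging over $s$ and summing over $c$, we obtain
\begin{equation*}
 \sum_c\min_{y\in B(x,\rho)}P(y,c)
 \ge\E_s\int_{\R^D} q_s(x,u)e^{-\eta_s(u)}\dd u
 =\E\bigl[e^{-\eta_s(U)}\bigr]
 \ge e^{-\E[\eta_s(U)]}.
\end{equation*}
Here the last two expectations are over $s$, $g$ and $g'$. By Lemmas~\ref{lem:leak} and~\ref{lem:budget},
\begin{equation*}
 \E\bigl[s\norm{h_s(U)}^2\bigr]
 \le\int_1^{\sqrt t}s\,e_x(s)\cdot\frac{2}{s\log t}\dd s
 \le\frac{4\log n}{\log t}.
\end{equation*}
Cauchy--Schwarz and $s\le\sqrt t$ now give $\E[\eta_s(U)]\le2\rho\sqrt{\log n/\log t}+\sqrt t\,\rho^2/2$.
\end{proof}

\subsubsection{What the Output Reveals About the First Noise}

In terms of mutual information, Lemma~\ref{lem:leak} is the chain $\E\norm{\E[g\mid U]}^2\le2I(g;U)\le\E\norm b^2$. Both steps are standard; the first follows, for example, from Talagrand's transport inequality~\cite{Tal96}. We give a direct proof.

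\begin{proof}[Proof of Lemma~\ref{lem:leak}]
Write $h=h_s$. Since $g$ is independent of $x+g'$,
\begin{equation*}
 \E\exp\left(\ip{h(x+g')}{g}-\tfrac12\norm{h(x+g')}^2\right)=1.
\end{equation*}
Condition on $g$, which fixes $b$, and apply the second identity of Fact~\ref{fact:gauss}(ii) to $g'$ with $v=b$. This replaces $x+g'$ by $U$ and yields
\begin{equation*}
 \E\exp\left(\ip{h(U)}{g}-\tfrac12\norm{h(U)}^2-\ip{g'}{b}-\tfrac12\norm b^2\right)=1.
\end{equation*}
By Jensen's inequality, the exponent has nonpositive mean. We have $\E\ip{h(U)}{g}=\E\norm{h(U)}^2$, because $h(U)=\E[g\mid U]$. We also have $\E\ip{g'}{b}=0$ by independence. Hence $\frac12\E\norm{h(U)}^2-\frac12\E\norm b^2\le0$.
\end{proof}

\subsubsection{The Denoising Error over All Scales}

Lemma~\ref{lem:budget} follows from Verd\'u's mismatched version~\cite{Ver10} of the I-MMSE identity of Guo, Shamai and Verd\'u~\cite{GSV05}. The case we need is a short computation.

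\begin{proof}[Proof of Lemma~\ref{lem:budget}]
Let $f(s)=\E[\log Z]$, with $Z$ as in~\eqref{eq:b}. The function $f$ is continuous on $[0,\infty)$. It satisfies $f(0)=\log|X|\le\log n$, and $f\ge0$ because $Z\ge1$. Since $X$ is finite, we may differentiate under the expectation for $s>0$:
\begin{equation*}
 f'(s)=\E\left[\frac{\ip{g}{b}}{2\sqrt s}-\frac12\sum_yw_y\norm{v_y}^2\right].
\end{equation*}
As a function of $g$, the weight $w_y$ has gradient $\sqrt s\,w_y(v_y-b)$. So Fact~\ref{fact:gauss}(iii) gives
\begin{equation*}
 \E\ip{g}{b}=\sqrt s\;\E\left[\sum_yw_y\norm{v_y}^2-\norm b^2\right].
\end{equation*}
Therefore $f'(s)=-e_x(s)/2$, and $\int_0^Se_x(s)\dd s=2(f(0)-f(S))\le2\log n$ for every $S>0$.
\end{proof}

\subsection{Proof of the Upper Bound}\label{sec:finish}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Let $2\le t\le n$, and put $A=40000\log n/(t\sqrt{\log t})$. We achieve probability $e^{-2A}$.

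Suppose first that $A\ge\log n$. Choose $z\in X$ uniformly, make $B(z,\Delta/t)$ one cluster, and make all other points singletons. Each point is padded with probability at least $1/n\ge e^{-A}$.

Now suppose that $A<\log n$, which forces $t\ge4$. Since $\rho=96\sqrt{8\log n}/t$,
\begin{equation*}
 2\rho\sqrt{\frac{\log n}{\log t}}+\frac{\sqrt t\,\rho^2}{2}
 \le\frac{544\log n}{t\sqrt{\log t}}+\frac{36864\log n}{t^{3/2}}\le A.
\end{equation*}
Lemmas~\ref{lem:near} and~\ref{lem:overlap} therefore give, for every $x\in X$,
\begin{equation}\label{eq:mass}
 \sum_c\pi^P_x(c)\ge e^{-A}-2n^{-3}.
\end{equation}
We have $e^{-A}\ge1/n$, and $t\le n$ implies $A\ge6n^{-2}$. Hence
\begin{equation}\label{eq:slack}
 e^{-A}-3n^{-3}\ge e^{-A}(1-3n^{-2})\ge e^{-A-6n^{-2}}\ge e^{-2A}.
\end{equation}
By Lemma~\ref{lem:rounding}, Algorithm~\ref{alg:round} with $Q=P$ has the required guarantee. Appendix~\ref{sec:impl} uses the spare term $n^{-3}$ to obtain polynomial running time.
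\end{proof}

\section{A Matching Lower Bound}\label{sec:lower}

For integers $1\le k\le d$ and $m\ge2$, let
\begin{equation*}
 X_{d,k,m}=\left\{x\in\left\{0,\tfrac1m,\dots,1\right\}^d:\text{at most $k$ coordinates of $x$ lie outside }\{0,1\}\right\}.
\end{equation*}
This is a grid on the $k$-dimensional faces of the cube. We equip it with the $\ell_p$ metric, where $1\le p\le2$.

\begin{lemma}[Isoperimetry of the skeleton]\label{lem:skeleton}
Let $\Delta=\frac12(d/4)^{1/p}$ and $r=(2k)^{1/p}/m$. There is a probability measure $\mu$ on $X_{d,k,m}$ such that, in every $\Delta$-bounded partition, the $r$-padded points have measure at most $\exp(-k/(2000m))$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
We may assume $t\ge3$, since the example for $t=3$ also serves for $2\le t<3$ with a smaller $c$. Set
\begin{equation*}
 d=\left\lfloor\frac{\log n}{20}\right\rfloor,\qquad
 k=\left\lceil\frac{d}{\log t}\right\rceil,\qquad
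 m=\left\lceil2t\left(\frac{8k}{d}\right)^{1/p}\right\rceil.
\end{equation*}
For large $n$ we have $1\le k\le d$ and $2\le m\le17t\le t^4$. Each coordinate of a point is $0$, $1$ or fractional, so
\begin{equation*}
 |X_{d,k,m}|\le3^dm^k\le3^d\cdot m^{d/\log t}\cdot m\le3^de^{4d}\cdot17\sqrt n\le n
\end{equation*}
for large $n$. The choice of $m$ gives $r\le\Delta/t$ in Lemma~\ref{lem:skeleton}. Moreover,
\begin{equation*}
 \frac km\ge\frac{k}{4t(8k/d)^{1/p}}\ge\frac{d}{32t}\left(\frac kd\right)^{1-1/p}\ge\frac{d}{32t(\log t)^{1-1/p}}.
\end{equation*}
For a random $\Delta$-bounded partition, the $\mu$-average of $\Prb[x\text{ is }(\Delta/t)\text{-padded}]$ is at most $\exp(-k/(2000m))$. Some $x$ does not exceed this average.
\end{proof}

We now prove Lemma~\ref{lem:skeleton}. The Brunn--Minkowski inequality is the usual tool for lower bounds on partitions of $\R^d$; see~\cite{Fil24}. We transfer it to the skeleton by a nonlinear map.

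\subsection{The Staircase Map}

Put
\begin{equation*}
 \theta=\frac{k}{100dm}\le\frac1{200},\qquad
 \omega=(m-1)\theta\le\frac{k}{100d},\qquad
 \alpha=\frac{1-\omega}{2}\ge0.495.
\end{equation*}
Divide $[0,1]$ into the intervals $I_0=[0,\alpha)$, $I_m=[\alpha+\omega,1]$, and $I_j=[\alpha+(j-1)\theta,\alpha+j\theta)$ for $1\le j\le m-1$. Let $T(z)=j/m$ for $z\in I_j$, and apply $T$ to vectors coordinatewise.

Let $W=[\alpha,\alpha+\omega)$, and let $G$ be the set of $z\in[0,1]^d$ with at most $k$ coordinates in $W$. Then $T$ maps $G$ into $X_{d,k,m}$, and $\vol(G)\ge0.99$ by Markov's inequality. We take $\mu$ to be the law of $T(z)$ for $z$ uniform in $G$. Finally, let $H=[0,\theta)^d$.

\begin{lemma}\label{lem:stair}
The following hold.
\begin{enumerate}
\item[(i)] If $z,z'\in G$ and $\norm{z-z'}_\infty<\theta$, then $\norm{T(z)-T(z')}_p\le r$.
\item[(ii)] If $K\subseteq X_{d,k,m}$ has diameter at most $\Delta$, then $\vol(T^{-1}(K))\le e^{-d/10}$.
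\item[(iii)] $\vol(G+H)\le(1+\theta)^de^{\theta d/49}\vol(G)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) If $T(z_i)\ne T(z_i')$, then $z_i$ and $z_i'$ lie in adjacent intervals. The two values then differ by $1/m$. Since $m\ge2$, one of $z_i,z_i'$ lies in $W$. This happens for at most $2k$ indices $i$.

(ii) Fix $x\in K$. Call coordinate $i$ of $z$ \emph{far} if $x_i\le\frac12$ and $z_i\in I_m$, or if $x_i>\frac12$ and $z_i\in I_0$. A far coordinate contributes at least $2^{-p}$ to $\norm{T(z)-x}_p^p$. So every $z\in T^{-1}(K)$ has at most $2^p\Delta^p=d/4$ far coordinates. For uniform $z\in[0,1]^d$, the coordinates are far independently with probability $\alpha$. Hoeffding's inequality bounds the volume by $\exp(-2\cdot0.245^2d)\le e^{-d/10}$.

(iii) Let $W'=[\alpha+\theta,\alpha+\omega)$. If $z\in G$, $v\in H$ and $z_i+v_i\in W'$, then $z_i\in W$. Hence every point of $G+H$ lies in $[0,1+\theta]^d$ and has at most $k$ coordinates in $W'$.

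Write $F(q)=\Prb[\Bin(d,q)\le k]$ and $\omega'=(\omega-\theta)/(1+\theta)$. Then $\vol(G)=F(\omega)$ and $\vol(G+H)\le(1+\theta)^dF(\omega')$. For $0\le q\le\omega$, Markov's inequality gives
\begin{equation*}
 -F'(q)=d\cdot\Prb[\Bin(d-1,q)=k]\le d\cdot\frac{dq}{k}\le\frac{d}{100}.
\end{equation*}
Since $0\le\omega-\omega'\le2\theta$ and $F(\omega)\ge0.99$, we conclude that
\begin{equation*}
 F(\omega')\le F(\omega)+\frac{\theta d}{50}\le F(\omega)\,e^{\theta d/49}.\qedhere
\end{equation*}
\end{proof}

\subsection{Proof of the Isoperimetric Bound}

\begin{proof}[Proof of Lemma~\ref{lem:skeleton}]
Fix a $\Delta$-bounded partition. For each cluster $K$, let
\begin{equation*}
 S_K=\{z\in G:T(z)\in K\text{ and $T(z)$ is $r$-padded}\}.
\end{equation*}
This is a finite union of boxes. Suppose that $z+H$ and $z'+H$ intersect, with $z\in S_K$ and $z'\in S_{K'}$. Then $\norm{z-z'}_\infty<\theta$, so $T(z')\in B(T(z),r)\subseteq K$ by Lemma~\ref{lem:stair}(i). Thus $K=K'$, and the sets $S_K+H$ are disjoint subsets of $G+H$.

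For nonempty $S_K$, the Brunn--Minkowski inequality and Lemma~\ref{lem:stair}(ii) give
\begin{equation*}
 \vol(S_K+H)\ge\bigl(\vol(S_K)^{1/d}+\theta\bigr)^d
 \ge\vol(S_K)\bigl(1+e^{1/10}\theta\bigr)^d
 \ge\vol(S_K)(1+1.1\theta)^d.
\end{equation*}
Sum over $K$ and apply Lemma~\ref{lem:stair}(iii). Since $\theta\le1/200$, the measure of the padded points is
\begin{equation*}
 \frac{\sum_K\vol(S_K)}{\vol(G)}
 \le\left(\frac{1+\theta}{1+1.1\theta}\right)^de^{\theta d/49}
 \le e^{-0.09\theta d+\theta d/49}
 \le e^{-\theta d/20}
 =e^{-k/(2000m)}.\qedhere
\end{equation*}
\end{proof}

\section{Conclusion}

We have determined the padding parameter of finite Euclidean sets, and of finite subsets of $L_p$ for $2<p<\infty$, up to constant factors. We have also determined the exponent of the padding probability for all $2\le t\le\sqrt n$. For $p=1$, Theorems~\ref{thm:general} and~\ref{thm:lower} match, so nothing is gained over general metrics.

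The range $1<p<2$ remains open. There Theorem~\ref{thm:lower} gives a lower bound, but the reduction of Appendix~\ref{sec:lp} is unavailable because the Mazur map into $L_2$ is not Lipschitz. We expect the lower bound to be tight.

\begin{conjecture}
For every fixed $1<p<2$, every $n$-point subset of $L_p$ has padding parameter $O\bigl(\log n/(\log\log n)^{1-1/p}\bigr)$.
\end{conjecture}

\begin{thebibliography}{KLMN05}
\small

\bibitem[AP90]{AP90}
B.~Awerbuch and D.~Peleg. Sparse partitions. In \emph{FOCS}, 1990.

\bibitem[Bar96]{Bar96}
Y.~Bartal. Probabilistic approximation of metric spaces and its algorithmic applications. In \emph{FOCS}, 1996.

\bibitem[BNS13]{BNS13}
N.~Buchbinder, J.~Naor, and R.~Schwartz. Simplex partitioning via exponential clocks and the multiway cut problem. In \emph{STOC}, 2013.

\bibitem[CCG+98]{CCG+98}
M.~Charikar, C.~Chekuri, A.~Goel, S.~Guha, and S.~Plotkin. Approximating a finite metric by a small number of tree metrics. In \emph{FOCS}, 1998.

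\bibitem[CF25]{CF25}
J.~Conroy and A.~Filtser. How to protect yourself from threatening skeletons: Optimal padded decompositions for minor-free graphs. In \emph{STOC}, 2025. arXiv:2504.00278.

\bibitem[Fil24]{Fil24}
A.~Filtser. Scattering and sparse partitions, and their applications. \emph{ACM Transactions on Algorithms}, 2024. arXiv:2001.04447.

\bibitem[GKL03]{GKL03}
A.~Gupta, R.~Krauthgamer, and J.~R.~Lee. Bounded geometries, fractals, and low-distortion embeddings. In \emph{FOCS}, 2003.

\bibitem[GSV05]{GSV05}
D.~Guo, S.~Shamai, and S.~Verd\'u. Mutual information and minimum mean-square error in Gaussian channels. \emph{IEEE Transactions on Information Theory}, 51(4), 2005.

\bibitem[JL84]{JL84}
W.~B.~Johnson and J.~Lindenstrauss. Extensions of Lipschitz mappings into a Hilbert space. \emph{Contemporary Mathematics}, 26, 1984.

\bibitem[KLMN05]{KLMN05}
R.~Krauthgamer, J.~R.~Lee, M.~Mendel, and A.~Naor. Measured descent: A new embedding method for finite metrics. \emph{Geometric and Functional Analysis}, 15(4), 2005.

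\bibitem[KP25]{KP25}
R.~Krauthgamer and N.~Petruschka. Lipschitz decompositions of finite $\ell_p$ metrics. In \emph{SoCG}, 2025. arXiv:2502.01120.

\bibitem[KPR93]{KPR93}
P.~Klein, S.~Plotkin, and S.~Rao. Excluded minors, network decomposition, and multicommodity flow. In \emph{STOC}, 1993.

\bibitem[KPS25]{KPS25}
R.~Krauthgamer, N.~Petruschka, and S.~Sapir. The power of recursive embeddings for $\ell_p$ metrics. In \emph{FOCS}, 2025.

\bibitem[KT02]{KT02}
J.~Kleinberg and \'E.~Tardos. Approximation algorithms for classification problems with pairwise relationships: Metric labeling and Markov random fields. \emph{Journal of the ACM}, 49(5), 2002.

\bibitem[LN03]{LN03}
J.~R.~Lee and A.~Naor. Metric decomposition, smooth measures, and clustering. Manuscript, 2003.

\bibitem[LN05]{LN05}
J.~R.~Lee and A.~Naor. Extending Lipschitz functions via random metric partitions. \emph{Inventiones Mathematicae}, 160(1), 2005.

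\bibitem[LS93]{LS93}
N.~Linial and M.~Saks. Low diameter graph decompositions. \emph{Combinatorica}, 13(4), 1993.

\bibitem[MN07]{MN07}
M.~Mendel and A.~Naor. Ramsey partitions and proximity data structures. \emph{Journal of the European Mathematical Society}, 9(2), 2007.

\bibitem[Nao24]{Nao24}
A.~Naor. \emph{Extension, Separation and Isomorphic Reverse Isoperimetry}. Memoirs of the European Mathematical Society 11, 2024.

\bibitem[NR26]{NR26}
A.~Naor and K.~Ren. Euclidean embedding, randomized clustering, and Lipschitz extension for finite and doubling subsets of $L_p$ when $p>2$. \emph{Ars Inveniendi Analytica}, Paper No.~2, 2026. arXiv:2502.10543.

\bibitem[Rao99]{Rao99}
S.~Rao. Small distortion and volume preserving embeddings for planar and Euclidean metrics. In \emph{SoCG}, 1999.

\bibitem[Tal96]{Tal96}
M.~Talagrand. Transportation cost for Gaussian and other product measures. \emph{Geometric and Functional Analysis}, 6(3), 1996.

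\bibitem[Ver10]{Ver10}
S.~Verd\'u. Mismatched estimation and relative entropy. \emph{IEEE Transactions on Information Theory}, 56(8), 2010.

\end{thebibliography}

\appendix

\section{Extension to \texorpdfstring{$L_p$}{Lp}}\label{sec:lp}

We halve the diameter repeatedly, each time mapping a cluster into $L_2$ by the Mazur map. This scheme was developed for separating partitions in~\cite{KP25,KPS25,NR26}.

Fix $2<p<\infty$, and let $M(f)=\operatorname{sign}(f)|f|^{p/2}$. For $f,f'$ in the unit ball of $L_p$, we have the classical estimates
\begin{equation}\label{eq:mazur}
 2^{1-p/2}\norm{f-f'}_p^{p/2}\le\norm{M(f)-M(f')}_2\le\frac p2\norm{f-f'}_p.
\end{equation}
The left one follows from the same inequality for real numbers. The right one follows by differentiating along the segment from $f$ to $f'$ and applying H\"older's inequality.

\begin{proof}[Proof of Theorem~\ref{thm:lp}]
Scale so that $\Delta=1$, and put $\varepsilon=2^{2-p}/p\le\frac12$. If $t<\varepsilon^{-2}$, the single random ball of Section~\ref{sec:finish} gives probability $1/n$, which suffices for a large enough $C_p$. So assume $\varepsilon^{-2}\le t\le n$.

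Let $J$ be the least integer with $2^J\ge8\sqrt{\log t}$. Start with the $2^J$-bounded partition of Theorem~\ref{thm:general}. It makes each point $(1/t)$-padded with probability at least $\exp(-2\log n/(t\sqrt{\log t}))$.

For $j=J,\dots,1$, refine the current $2^j$-bounded partition as follows. For each cluster $K$, choose $x_K\in K$ and define the injective map $\Psi(x)=M(2^{-j}(x-x_K))$ on $K$. Partition $\Psi(K)$ by Theorem~\ref{thm:upper} with fresh randomness, using diameter bound $2^{1-p}$, parameter $t_j=\varepsilon2^jt$, and $n^5$ in place of $n$. This is allowed because
\begin{equation*}
 2\sqrt t\le t_j\le8t\sqrt{\log t}\le n^5.
\end{equation*}
Then pull the partition back to $K$.

By~\eqref{eq:mazur}, points at distance more than $2^{j-1}$ have images at distance more than $2^{1-p}$. So the new partition is $2^{j-1}$-bounded. Also by~\eqref{eq:mazur}, points at distance at most $1/t$ have images at distance at most $p2^{-j-1}/t=2^{1-p}/t_j$. Thus, conditional on the current partition, a $(1/t)$-padded point stays padded with probability at least
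\begin{equation*}
 \exp\left(-\frac{5C\log n}{t_j\sqrt{\log t_j}}\right)\ge\exp\left(-\frac{8C}{\varepsilon2^j}\cdot\frac{\log n}{t\sqrt{\log t}}\right).
\end{equation*}
The final partition is $1$-bounded. Multiplying these bounds over $j$ gives the claim with constant $2+8C/\varepsilon$.
\end{proof}

\section{Polynomial-Time Implementation}\label{sec:impl}

We count arithmetic operations, evaluations of elementary functions, and draws of uniform, exponential and Gaussian variables as single steps. Algorithms~\ref{alg:center} and~\ref{alg:round} then run in time polynomial in $n$ and $D$. The only remaining issue is that $P$ is not given explicitly.

Run Algorithm~\ref{alg:center} independently $N=n^{10}$ times on each input, and let $\widehat P$ be the stochastic matrix of empirical frequencies. Each entry satisfies $\E|\widehat P(y,c)-P(y,c)|\le N^{-1/2}=n^{-5}$. For every $x\in X$,
\begin{equation*}
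 \sum_c\pi^{\widehat P}_x(c)\ge\sum_c\pi^P_x(c)-\sum_{y,c\in X}|\widehat P(y,c)-P(y,c)|.
\end{equation*}
By~\eqref{eq:mass}, the left-hand side has expectation at least $e^{-A}-3n^{-3}$.

Now run Algorithm~\ref{alg:round} with $Q=\widehat P$. Lemma~\ref{lem:rounding} holds for every stochastic matrix, so the output is always $\Delta$-bounded. By the same lemma and~\eqref{eq:slack}, each point is $(\Delta/t)$-padded with probability at least $e^{-2A}$. This completes the proof of Theorem~\ref{thm:upper}.

\end{document}
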